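\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hom}{Hom}

\title[Higher order embeddings of Abelian varieties]{Higher order embeddings of Abelian varieties and polarizations of type $(1,1,d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
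We give a Reider type criterion for $k$-very ampleness on Abelian varieties of any dimension $g$. It implies that a polarization of type $(d_1,\dots,d_g)$ on an Abelian variety of Picard number one is $k$-very ample as soon as $d_g>2^{g-1}(k+1)$. For every $g$ the constant $2^{g-1}$ is best possible.

Combining this with two degenerations, we solve the problem completely for the general threefold of type $(1,1,d)$: the polarization is $k$-very ample if and only if $d\geq 4k+5$, or $d=4k+4$ and $k$ is even.
\end{abstract}

\maketitle

\section*{Introduction.}

Let an Abelian variety $A$ of dimension $g$ be mapped to projective space by the $d$ sections of an ample line bundle $L$. How short can a linearly dependent subscheme of $A$ be?

For a general polarization of type $(1,\dots,1,d)$ the answer is: about $d/2^{g-1}$. This number comes from halving. A square root of $L$, if it existed, would have $d/2^g$ sections, and a dependent subscheme must have room for two copies of them.

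To be precise, call a finite subscheme $Z$ {\bf dependent} if $H^0(L)\to H^0(L|_Z)$ is not surjective, and let $\nu(A,L)$ be the least length of a dependent subscheme. Then $L$ is {\bf $k$-very ample}, in the sense of Beltrametti and Sommese \cite{be-so}, exactly when $\nu(A,L)>k+1$. For $k=0$ this is base point freeness, and for $k=1$ it is very ampleness.

On Abelian surfaces the question was settled by Bauer and Szemberg \cite{ba-sz} and by Terakawa \cite{terakawa}: if the Picard number is one, a polarization of type $(1,d)$ is $k$-very ample if and only if $d\geq 2k+3$.

On Abelian threefolds there is the Reider type theorem of Bayer, Bertram, Macr\`i and Toda \cite{bbmt}, which holds unconditionally by \cite[Corollary 1.5]{bms}. Besides conditions on divisors and curves it requires $L^3>49(k+1)$, that is, $d>\frac{49}{6}(k+1)$ for the type $(1,1,d)$.

In arbitrary dimension, Debarre, Hulek and Spandaw \cite{dhs} proved that a general polarization of type $(1,\dots,1,d)$ is very ample for $d>2^g$. Their degenerate varieties contain lines, so they are never $2$-very ample. For larger $k$, the bounds in the literature that we know go through the separation of $k$-jets, which forces $d$ to grow like $k^g$. For instance, the results of Caucci \cite{caucci} and Ito \cite{ito} give $k$-very ampleness of the general polarization for $d\geq\sum_{i=0}^g(k+1)^i$.

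Our first result holds for every polarized Abelian variety. We write $\phi_L:A\to\hat A$ for the isogeny onto the dual variety defined by $L$.

\begin{thm}\label{reider}
Let $L$ be an ample line bundle on a complex Abelian variety $A$ of dimension $g$. If $L$ is not $k$-very ample, then there is a non zero nef class $D\in\NS(\hat A)$ such that
$$2^{g-1}(k+1)\,L-\phi_L^*D$$
is nef.
\end{thm}

This leads to the answer announced above.

\begin{thm}\label{asymptotic}
Let $(A,L)$ be of type $(d_1,\dots,d_g)$, and assume either that $A$ has Picard number one or that $(A,L)$ is general. Then $L$ is $k$-very ample whenever
$$d_g>2^{g-1}(k+1).$$
If the type is $(1,\dots,1,d)$, then
$$d\ \leq\ 2^{g-1}\,\nu(A,L)\ \leq\ (d^{1/g}+6)^g .$$
\end{thm}

Hence the constant $2^{g-1}$ cannot be lowered in either theorem. The upper bound for $\nu$ is in fact valid for any line bundle with $d$ sections on any projective variety of dimension $g$. So, as $k\to\infty$, no $g$-dimensional variety has a $k$-very ample embedding in an asymptotically smaller projective space than a general Abelian variety does.

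For $g\geq4$ we determine only the leading term of $\nu$, and we do not claim that the bound is optimal for each $k$. For $g=3$ we find the exact value.

\begin{thm}\label{threefolds}
Let $(A,L)$ be a general polarized Abelian threefold of type $(1,1,d)$. Then $L$ is $k$-very ample if and only if
$$d\geq4k+5,\qquad\text{or}\qquad d=4k+4\ \text{ and $k$ is even}.$$
In all the other cases no polarization of type $(1,1,d)$ is $k$-very ample.
\end{thm}

The cases $k=0,1$ of Theorem \ref{threefolds} are due to \cite{dhs} and to Iyer \cite{iyer}, whose theorem we use. The inequality $d\geq 4k+5$ amounts to $L^3>24(k+1)$. The number $24$ already occurs in \cite[\S 3.1]{bbmt}, as the bound beyond which the complex considered there is destabilized.

Several ideas below come from earlier work. The passage to a non degenerate bilinear form, and the resulting estimate of a length by a rank, is the catalecticant method (see \cite{bu-bu}). The upper bound in Theorem \ref{asymptotic} is the argument by which Bernardi and Ranestad \cite{be-ra} bound the cactus rank of a form. Dividing a polarization by means of an isogeny is the device of Jiang and Pareschi \cite{ji-pa}, and the class $L/2$ is also the one used in \cite{bbmt}. Proposition \ref{fourier} is related to Zahariuc's interpolation theorem for fat points on Abelian surfaces \cite{zahariuc}, which we do not use. The theta series of Section \ref{Sdeg}, and their first degeneration, are those of \cite{dhs}.

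\section{Notation}

1) We work over $\CC$. An ample line bundle $L$ on $A=\CC^g/\Lambda$ has type $(d_1,\dots,d_g)$, with $d_i\,|\,d_{i+1}$, if its alternating form $\omega$ satisfies $\omega(e_i,f_j)=d_i\delta_{ij}$ for a symplectic basis $e_i,f_i$ of $\Lambda$. Then $\ker\phi_L$ has exponent $d_g$. Effective divisors on $A$ are nef. A class $D\in\NS(A)$ is divisible by $2$ if and only if $\phi_D$ kills the group $A[2]$ of $2$-torsion points. For these facts see \cite{b-l}.

\medskip

2) Algebraically equivalent ample line bundles are translates of each other, so $\nu(A,L)$ depends only on the polarization. The moduli space of a given type is irreducible, and its very general member has Picard number one. The locus where $\nu\leq n$ is Zariski closed. Indeed, dependence is a closed condition on the relative Hilbert scheme of $n$ points, which is proper over the base. ``General'' means: in a dense Zariski open set.

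\medskip

3) Let $Z$ be dependent. Then there is a linear form $\la\neq0$ on $H^0(L|_Z)$ which kills the image of $H^0(L)$. Trivialize $L|_Z$. The radical of the bilinear form
$$(f,f')\mapsto\la(ff')$$
is an ideal of $\hol_Z$ on which $\la$ vanishes. It defines a dependent subscheme whose length is the rank of the form. In particular, {\em if $Z$ has minimal length, the form is non degenerate.}

\medskip

4) For an Abelian variety $X$, let $\Phi_X:D^b(X)\to D^b(\hat X)$ be the Fourier--Mukai transform. We use the following results of Mukai \cite[Theorem 2.2, (3.1), (3.4), Proposition 3.11]{mukai}.
\begin{itemize}
\item $\Phi_X$ is an equivalence. It sends the skyscraper sheaf $\CC_x$ to a line bundle $\sP_x\in\Pic^0(\hat X)$.
\item $\Phi_X(\sF\otimes\sigma)\cong t_\sigma^*\Phi_X(\sF)$ for $\sigma\in\hat X$, functorially in $\sF$.
\item $\hat\pi^*\circ\Phi_X\cong\Phi_Y\circ\pi_*$ for an isogeny $\pi:X\to Y$.
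\item For $M$ ample, $\Phi_X(M)$ is a vector bundle and $\phi_M^*\Phi_X(M)\cong H^0(M)\otimes M^{-1}$.
\end{itemize}

\medskip

5) An isolated common zero of $N$ holomorphic functions of $N$ variables persists under small holomorphic deformations of the functions, and the nearby zeros are again isolated.

\section{Dependent subschemes and the Fourier--Mukai transform}

\subsection{The rank of a general restriction map.}

Let $M$ be an ample line bundle on an Abelian variety $X$, and let $W\subset X$ be a finite subscheme of length $N>0$. The restriction $M\to M|_W$ induces a map of vector bundles
$$u:\Phi_X(M)\to\sH:=\Phi_X(M|_W).$$
Its fibre at $\alpha\in\hat X$ is $H^0(M\otimes\alpha)\to H^0(M\otimes\alpha|_W)$. Let $\sF$ be the image of $u$, and let $r$ be the rank of $\sF$.

\begin{prop}\label{fourier}
If $r<N$, then $\Delta:=-c_1(\sF)$ is a non zero nef class on $\hat X$, and $rM-\phi_M^*\Delta$ is nef.
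\end{prop}

\begin{proof}
A composition series of $M|_W$ gives a filtration $0=\sH_0\subset\dots\subset\sH_N=\sH$ whose quotients are line bundles $\sP_x$. Hence every exterior power of $\sH$ is filtered by line bundles in $\Pic^0(\hat X)$. So the determinant of any subsheaf $\sG\subset\sH$ has a non zero map to such a line bundle. This shows:
\begin{equation}\label{negative}
-c_1(\sG)\ \text{ is nef for every subsheaf }\sG\subset\sH .
\end{equation}
In particular $\Delta$ is nef.

The sheaf $\phi_M^*\sF$ is a quotient of a direct sum of copies of $M^{-1}$, and $r$ of these copies generate it generically. We get a non zero map $M^{-r}\to\det\phi_M^*\sF$. Hence $rM-\phi_M^*\Delta$ is nef.

Assume now that $\Delta=0$, and compute degrees with respect to some ample class. Let $j$ be the largest index such that $\sG:=\sF+\sH_{j-1}$ has rank less than $N$. Then $\sG$ has rank $N-1$, and $\sF+\sH_j$ has rank $N$. By \eqref{negative},
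$$\deg\sG=\deg\sF+\deg\sH_{j-1}-\deg(\sF\cap\sH_{j-1})\geq0 .$$
So the double dual $\sQ$ of $\sH/\sG$ is a line bundle of degree $\leq0$. It receives a non zero map from $\sH_j/\sH_{j-1}=\sP_x$, whence $\sQ\cong\sP_x$.

We have found a non zero map $v:\sH\to\sP_x$ with $v\circ u=0$. Since $\Phi_X$ is an equivalence, $v$ comes from a non zero map $M|_W\to\CC_x$ whose composition with $M\to M|_W$ vanishes. This is absurd, because $M\to M|_W$ is a surjection of sheaves.
\end{proof}

\subsection{Halving the polarization.}

\begin{proof}[Proof of Theorem \ref{reider}]
Let $Z\subset A$ be dependent of minimal length $n\leq k+1$, and let $\la$ be as in item 3) of the Notation.

Let $h$ be the number of odd $d_i$. Let $\Lambda'\subset\Lambda$ be the sublattice obtained by replacing $e_i$ by $2e_i$ whenever $d_i$ is odd. We get an isogeny
$$\pi:X:=\CC^g/\Lambda'\to A$$
of degree $2^h$. Since $\omega/2$ is integral on $\Lambda'$, we have $\pi^*L\cong M^2$ for an ample line bundle $M$.

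The scheme $W:=\pi^{-1}(Z)$ is a disjoint union of $2^h$ copies of $Z$, so it has length $N=2^hn$. Let $\la'$ be the linear form on $H^0(M^2|_W)$ which equals $\la$ on each copy. It is the composition of $\la$ with the trace of $\pi$, so it kills $H^0(X,M^2)$.

For every $\alpha\in\hat X$, multiplication followed by $\la'$ is a perfect pairing
$$H^0(M\otimes\alpha|_W)\times H^0(M\otimes\alpha^{-1}|_W)\to\CC .$$
The images of $H^0(M\otimes\alpha)$ and $H^0(M\otimes\alpha^{-1})$ are orthogonal for this pairing. For general $\alpha$ both have dimension $r$. Therefore
$$2r\leq N=2^hn ,$$
and Proposition \ref{fourier} applies.

Set $D_0:=\hat\pi^*\Delta$, a non zero nef class on $\hat A$. From $\hat\pi\circ\phi_L\circ\pi=2\phi_M$ we obtain
$$\pi^*(2rL-\phi_L^*D_0)=4\,(rM-\phi_M^*\Delta)\quad\text{in }\NS(X).$$
Hence $2^hnL-\phi_L^*D_0$ is nef. If $h<g$ we take $D=D_0$, and we are done.

If $h=g$, it suffices to show that $D_0$ is divisible by $2$, for then we take $D=D_0/2$.

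Let $\sigma\in\hat A[2]$, and identify $\hat A$ with $\Hom(\Lambda,\RR/\ZZ)$. All the $d_i$ are odd, so $\omega$ is non degenerate modulo $2$. Thus $\sigma=\frac12\omega(y,\cdot)$ for some $y\in\Lambda$. Viewing $y$ as a point of $\ker\pi$, this says that $\hat\pi(\sigma)=\phi_M(y)$. Therefore $\sE:=\pi_*M$ satisfies
$$\sE\otimes\sigma\cong\pi_*(M\otimes\pi^*\sigma)\cong\pi_*t_y^*M\cong\sE .$$
Now $\hat\pi^*\sF$ is the image of $\Phi_A(\sE)\to\Phi_A(\sE|_Z)$, and the isomorphism $\sE\otimes\sigma\cong\sE$ is compatible with restriction to $Z$. Hence $t_\sigma^*\hat\pi^*\sF\cong\hat\pi^*\sF$. Taking determinants, we find $\phi_{D_0}(\sigma)=0$. So $\phi_{D_0}$ kills $\hat A[2]$, as required.
\end{proof}

\subsection{Subschemes supported at one point.}

The next lemma transposes the construction of \cite{be-ra} to an arbitrary variety.

\begin{lemma}\label{punctual}
Let $L$ be a line bundle with $h^0(L)=d\geq 1$ on a projective variety of dimension $g\geq1$. Then every smooth point supports a dependent subscheme of length at most $2^{1-g}(d^{1/g}+6)^g$.
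\end{lemma}

\begin{proof}
Let $\mathfrak m$ be the maximal ideal of the point, and let $m$ be the least integer with $\binom{m+g}{g}>d$. Then $m^g/g!\leq\binom{m-1+g}{g}\leq d$.

There is a linear form $\la\neq0$ on $\hol/\mathfrak m^{m+1}$ which kills $H^0(L)$. Put $a=\lfloor m/2\rfloor$. The ideal $\mathfrak m^{a+1}$ is isotropic for the form $\la(ff')$. So the rank of this form is at most twice the colength of $\mathfrak m^{a+1}$, which is
$$2\binom{a+g}{g}\leq\frac{2^{1-g}(m+2g)^g}{g!}\leq2^{1-g}\Big(d^{1/g}+\frac{2g}{(g!)^{1/g}}\Big)^g .$$
Since $(g!)^{1/g}\geq g/3$, we conclude by item 3) of the Notation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{asymptotic}]
By item 2) of the Notation we may assume that $A$ has Picard number one. Apply Theorem \ref{reider} with $k+1=\nu(A,L)$. Then $\phi_L^*D=cL$ for a rational number $c$ with $0<c\leq2^{g-1}\nu(A,L)$.

This means $\phi_L\phi_D\phi_L=c\,\phi_L$, so $\phi_D\phi_L$ is multiplication by $c$. Hence $c$ is an integer which kills $\ker\phi_L$, and $d_g\leq c\leq 2^{g-1}\nu(A,L)$. The remaining inequality is Lemma \ref{punctual}.
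\end{proof}

\section{Threefolds of type $(1,1,d)$ and their degenerations}\label{Sdeg}

\subsection{The theta series.}\label{SStheta}

The description which follows is that of \cite[\S\S 3--4]{dhs}, written multiplicatively.

Let $0<|q|<1$ and $E=\CC^*/q^{\ZZ}$. For $\gamma\in\CC^*$, the space
$$V:=\{f\in\hol(\CC^*)\mid f(qx)=\gamma x^{-d}f(x)\}$$
is the space of sections of a line bundle of degree $d$ on $E$.

Let $\alpha,\beta,t,T_1,T_2\in\CC^*$. For $p=(p_1,p_2)\in\ZZ^2$ write $\zeta^p:=\alpha^{p_1}\beta^{p_2}$ and $w^p:=w_1^{p_1}w_2^{p_2}$. For $f\in V$ set
$$\Theta_f(w,x):=\sum_{p\in\ZZ^2}T_1^{p_1(p_1-1)/2}\,T_2^{p_2(p_2-1)/2}\,t^{p_1p_2}\,w^p\,f(\zeta^px).$$
Let $\Gamma\subset(\CC^*)^3$ be the subgroup generated by
$$\gamma_1=(T_1,t,\alpha),\qquad\gamma_2=(t,T_2,\beta),\qquad\gamma_3=(\alpha^d,\beta^d,q).$$
We need the following facts.

\begin{enumerate}
\item Take $T_j=e^{2\pi i\tau_{jj}}$, $t=e^{2\pi i\tau_{12}}$ and $(\alpha,\beta,q)=(e^{2\pi i\tau_{j3}/d})_{j=1,2,3}$, with $\tau$ in the Siegel space. Then $A=(\CC^*)^3/\Gamma$ is the Abelian threefold with period matrix $(\tau,\operatorname{diag}(1,1,d))$. So the six parameters are local coordinates on the Siegel space.

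\item Translation by $\gamma_1,\gamma_2,\gamma_3$ multiplies $\Theta_f$ by $w_1^{-1}$, $w_2^{-1}$, $\gamma x^{-d}$ respectively. The $\Theta_f$ are exactly the sections of a line bundle $L$ of type $(1,1,d)$ on $A$. Changing $\gamma$ replaces $L$ by a translate.

\item By the functional equation, $|f(\zeta^px)|\leq Ce^{C|p|^2}$ for $x$ in a compact subset of $\CC^*$, locally uniformly in the parameters. Hence $\Theta_f$ extends holomorphically to $T_1=T_2=0$, where it becomes
\begin{equation}\label{limit}
f(x)+w_1f(\alpha x)+w_2f(\beta x)+t\,w_1w_2f(\alpha\beta x).
\end{equation}
\end{enumerate}

\subsection{The first degeneration: construction of dependent sets.}

Our aim here is the following.

\begin{prop}\label{existence}
If $d<4n$, every polarized Abelian threefold of type $(1,1,d)$ satisfies $\nu(A,L)\leq n$.
\end{prop}

For $n=1$ this holds because three ample divisors meet. From now on $n\geq2$ and $r:=4n-d\geq1$.

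The function $\theta(x):=\prod_{j\geq0}(1-q^jx)(1-q^{j+1}/x)$ has simple zeros at $q^{\ZZ}$, and $\theta(qx)=\theta(1/x)=-\theta(x)/x$. Consider the elliptic functions
$$F(x):=\frac{\theta(\alpha x/\beta)\,\theta(\beta x/\alpha)}{\theta(\alpha\beta x)\,\theta(x/(\alpha\beta))},\qquad
G(x):=\frac{\theta(x)\,\theta(\alpha\beta x)}{\theta(\alpha x)\,\theta(\beta x)} ,$$
and observe that $F(1/x)=F(x)$. We first solve a system of equations of Bethe ansatz type.

\begin{lemma}\label{bethe}
Let $\alpha=2$ and $\beta=3$. There are $t'\in\CC^*$ and arbitrarily small $q$ for which the system
\begin{equation}\label{system}
G(x_i)^r\prod_{j\neq i}F(x_i/x_j)=t'\qquad(i=1,\dots,n)
\end{equation}
has an isolated solution with the following property: the $4n$ points $x_i$, $\alpha x_i$, $\beta x_i$, $\alpha\beta x_i$ are distinct in $E$, and different from $1$.
\end{lemma}

\begin{proof}
Let $F_0,G_0$ be the rational functions obtained from $F,G$ by replacing $\theta(x)$ with $1-x$. They take the value $1$ at $0$ and at $\infty$, and
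$$F(x)=\prod_{j\in\ZZ}F_0(q^jx),\qquad G(x)=\prod_{j\in\ZZ}G_0(q^jx).$$
Put $\kappa=(\alpha-\alpha^{-1})(\beta-\beta^{-1})$ and $\kappa_\pm=(\alpha^{\pm1}-1)(\beta^{\pm1}-1)$. These numbers are non zero, and near $x=0$
$$F_0(x^{\pm1})=1+\kappa x+O(x^2),\qquad G_0(x^{\pm1})=1-\kappa_\pm x+O(x^2).$$

Write $n=2m+\iota$ with $\iota\in\{0,1\}$, and put $q=\eta^{m+1}$. We look for a solution consisting of $m$ pairs
$$x_j^\pm=\eta^j\xi_j\rho_j^{\pm1}\qquad(j=1,\dots,m),$$
together with one more point $x_0$ if $\iota=1$. The new unknowns $\xi_j,\rho_j,x_0$ will stay near fixed points of $\CC^*$ as $\eta\to0$.

The equations for $x_j^\pm$ read $F(\rho_j^2)R_j^\pm=t'$, where $R_j^\pm$ is the product of all the factors other than $F(x_j^\pm/x_j^\mp)$. The function $R_j^\pm$ is holomorphic at $\eta=0$. Only the indices $j\pm1$ modulo $m+1$ contribute to its linear term, where $G$ is counted with the index $0$. We find
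$$R_j^\pm=1+\eta\,\big(a_j\xi_j\rho_j^{\pm1}+b_j\xi_j^{-1}\rho_j^{\mp1}\big)+O(\eta^2),$$
where
\begin{align*}
a_j&=\kappa(\rho_{j-1}+\rho_{j-1}^{-1})/\xi_{j-1}\quad(j>1), & a_1&=\iota\kappa/x_0-r\kappa_+,\\
b_j&=\kappa(\rho_{j+1}+\rho_{j+1}^{-1})\,\xi_{j+1}\quad(j<m), & b_m&=\iota\kappa x_0-r\kappa_- .
\end{align*}
Replace these two equations by $F(\rho_j^2)R_j^+=t'$ and $(R_j^+-R_j^-)/\eta=0$. The new system is holomorphic at $\eta=0$, where it becomes
\begin{equation}\label{limitsystem}
F_0(\rho_j^2)=t',\qquad(\rho_j-\rho_j^{-1})(a_j\xi_j-b_j/\xi_j)=0,
\end{equation}
together with $G_0(x_0)^r=t'$ if $\iota=1$.

If $\iota=0$, choose $t'$ general. If $\iota=1$, choose $x_0$ general and put $t'=G_0(x_0)^r$. In both cases $a_1b_m\neq0$; here we use $r\geq1$.

Take all the $\rho_j$ equal to one solution $\rho$ of $F_0(\rho^2)=t'$. By generality, $\rho\in\CC^*$, $\rho^4\neq1$, and $\rho^2\notin\{\alpha^i\beta^j\mid -1\leq i,j\leq1\}$. Put
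$$K=\kappa(\rho+\rho^{-1})\neq 0,\qquad\xi_0=K/a_1,\qquad\xi_{m+1}=b_m/K .$$
The remaining equations in \eqref{limitsystem} say that $\xi_0,\xi_1,\dots,\xi_{m+1}$ is a geometric progression. They have exactly $m+1$ solutions. So the system at $\eta=0$ has an isolated solution, and this persists for small $\eta\neq0$.

Finally, points with different indices $j$ have different orders of magnitude modulo $q^\ZZ$. For points with the same index, the required property follows from the choice of $\rho$ and $x_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{existence}]
Take $\alpha,\beta,q,t'$ and a solution $(x_i^0)$ as in Lemma \ref{bethe}. Put $t=t'F(1)$ and $\gamma=(-1)^r(\alpha\beta)^{2n}\prod_i(x_i^0)^4$. Consider the holomorphic map
$$\Psi:(\CC^*)^{4n}\to V^\vee,\qquad(\la_i,w_{i1},w_{i2},x_i)_{i}\mapsto\Big(f\mapsto\sum_i\la_i\Theta_f(w_i,x_i)\Big).$$

\medskip

{\bf Claim.} {\em For $T_1=T_2=0$, the fibre $\Psi^{-1}(0)$ contains a point with $x_i=x_i^0$ at which it has dimension at most $r$.}

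\medskip

Assume the Claim. Since $4n-r=d$, this point is an isolated zero of $\Psi$ on a suitable slice of dimension $d$. So $\Psi$ has a nearby zero for all nearby values of $(q,\alpha,\beta,t,T_1,T_2)$.

For $T_1,T_2$ small and non zero, the corresponding $n$ points of $A$ are distinct. Indeed, they lie in a fixed compact subset of $(\CC^*)^3$, so only a power of $\gamma_3$ could identify two of them, while the $x_i$ are distinct in $E$. These points are dependent. Thus $\nu\leq n$ on a non empty open subset of the Siegel space, hence everywhere by item 2) of the Notation.

\medskip

{\bf Proof of the Claim.} Let $(x_i)$ be close to $(x_i^0)$, and let $S$ be the set of the $4n$ points $x_i,\alpha x_i,\beta x_i,\alpha\beta x_i$. By \eqref{limit}, the zeros of $\Psi$ with these $x_i$ correspond bijectively to the linear relations $\sum_{z\in S}c(z)f(z)=0$ on $V$ in which all $c(z)\neq0$ and
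\begin{equation}\label{cross}
c(x_i)\,c(\alpha\beta x_i)=t\;c(\alpha x_i)\,c(\beta x_i)\qquad(i=1,\dots,n).
\end{equation}

The space of all relations has dimension $4n-d=r$. To describe it, set
$$y(x)=\prod_i\theta(x/x_i),\qquad\sigma(x)=y(x)\,y(x/\alpha)\,y(x/\beta)\,y(x/(\alpha\beta)).$$
The functions $s\in\hol(\CC^*)$ such that $fs/\sigma$ is $q$-periodic for all $f\in V$ also form a space of dimension $r$. Its elements are the scalar multiples of the products $\prod_{l=1}^r\theta(x/u_l)$ with
\begin{equation}\label{abel}
(-1)^r\gamma\prod_lu_l=(\alpha\beta)^{2n}\prod_ix_i^4 .
\end{equation}
By the residue theorem on $E$, the numbers $c(z)=s(z)/(z\sigma'(z))$ give a relation. It is non zero if $s\neq0$, because $r<4n$. So every relation arises in this way.

For $z=\alpha^a\beta^bx_i\in S$ we have
$$z\sigma'(z)=x_iy'(x_i)\prod_{(a',b')\in\{0,1\}^2,\ (a',b')\neq(a,b)}y(\alpha^{a-a'}\beta^{b-b'}x_i).$$
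Substituting, we obtain
$$\frac{c(x_i)\,c(\alpha\beta x_i)}{c(\alpha x_i)\,c(\beta x_i)}=\frac{s(x_i)\,s(\alpha\beta x_i)}{s(\alpha x_i)\,s(\beta x_i)}\cdot\frac{y(\alpha x_i/\beta)\,y(\beta x_i/\alpha)}{y(\alpha\beta x_i)\,y(x_i/(\alpha\beta))} .$$
So \eqref{cross} is equivalent to
\begin{equation}\label{fullsystem}
\prod_{l=1}^rG(x_i/u_l)\prod_{j\neq i}F(x_i/x_j)=t'\qquad(i=1,\dots,n).
\end{equation}
By Lemma \ref{bethe} and the choice of $\gamma$, the values $x_i=x_i^0$, $u_l=1$ give a zero of $\Psi$.

Let $B\subset E^n\times\operatorname{Sym}^rE$ be the solution set of \eqref{fullsystem} near this point. Our solution is isolated in its fibre over $\operatorname{Sym}^rE$, so $\dim B\leq r$.

Now $B$ is invariant under multiplying all the $x_i$ and $u_l$ by one number $v$ close to $1$. This operation changes the quotient of the two sides of \eqref{abel} by $v^{d}$. Hence \eqref{abel} cuts out in $B$ a subset of dimension at most $r-1$. Adding the scalar factor in $s$, we get dimension at most $r$.
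\end{proof}

\subsection{The second degeneration: a parity obstruction.}

We now let $t$ tend to zero together with $T_1$ and $T_2$. Fix $q$ and $\gamma$, and fix $\alpha,\beta$ whose classes in $E$ are linearly independent over $\ZZ$. For small real $\e>0$, let $(A_\e,L_\e)$ be given by $T_1=T_2=\e^2$ and $t=\e$. After replacing $w$ by $\e w$, the sections become
$$\Theta_f=\sum_{p\in\ZZ^2}\e^{Q(p)}w^pf(\zeta^px),\qquad Q(p):=p_1^2+p_1p_2+p_2^2 .$$

\begin{prop}\label{parity}
Let $d=4n$. If $\nu(A_\e,L_\e)\leq n$ for a sequence of values $\e\to0$, then $n$ is even.
\end{prop}

A dependent subscheme may become dependent for a trivial reason in the limit, for instance by falling into a line. So we take the limit of the linear relation rather than of the subscheme.

\begin{proof}
We pass to subsequences freely, and $C$ denotes constants independent of $\e$ and $p$.

\medskip

{\bf Step 1: the limit relation.} Lift a dependent subscheme of length $n$ isomorphically to a subscheme $Z_\e\subset(\CC^*)^3$. Let $\la_\e\neq0$ be a linear form on $\hol(Z_\e)$ which kills all the $\Theta_f$.

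Choose the lift in a fundamental parallelepiped for $\log|\Gamma|$. Then, on the support of $Z_\e$, the coordinate $x$ stays in a compact subset of $\CC^*$, and $\e^{C}\leq|w_j|\leq\e^{-C}$. We may assume that the $x$-coordinates of the points converge. Translating each point by a fixed word in $\gamma_1,\gamma_2,\gamma_3$ preserves these bounds, up to changing $C$. So we may also assume:
\begin{equation}\label{separate}
\text{two limits which are congruent modulo }\langle\alpha,\beta,q\rangle\text{ are equal.}
\end{equation}

Let $\chi_\e$ be the characteristic polynomial of $x$ on $\hol(Z_\e)$, and let $\chi_0=\lim\chi_\e$. For $f\in\hol(\CC^*)$ define
$$\mu_{\e,p}(f):=\e^{Q(p)}\la_\e(w^pf(x)),\qquad\|\mu_{\e,p}\|:=\max_{0\leq i<n}|\mu_{\e,p}(x^i)| .$$
These linear forms vanish on the multiples of $\chi_\e$, and they are not all zero. The remainder of $f$ modulo $\chi_\e$ is given by a Cauchy integral over a fixed contour $\mathcal C\subset\CC^*$. Hence $|\mu_{\e,p}(f)|\leq C\|\mu_{\e,p}\|\sup_{\mathcal C}|f|$.

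By the Cayley--Hamilton theorem for $w_1$ and $w_2$, the element $w^p\in\hol(Z_\e)$ is a combination of the $w^{p'}$ with $0\leq p'_1,p'_2<n$, with coefficients bounded by $\e^{-C(|p|+1)}$. Therefore
$$\|\mu_{\e,p}\|\leq\e^{Q(p)-C(|p|+1)}\max_{0\leq p_1',p_2'<n}\|\mu_{\e,p'}\| .$$
So we can normalize $\la_\e$ by $\max_p\|\mu_{\e,p}\|=1$. Then $\|\mu_{\e,p}\|\leq\e^{Q(p)/2}$ for all $p$ outside a fixed finite set.

We may thus assume that each $\mu_{\e,p}$ converges to a linear form $\mu_p$ which kills the multiples of $\chi_0$. Only finitely many $\mu_p$ are non zero, and at least one is. By the growth estimate in (3) of subsection \ref{SStheta} and dominated convergence, the equations $\la_\e(\Theta_f)=0$ give
\begin{equation}\label{relation}
\sum_p\mu_p\big(f(\zeta^px)\big)=0\qquad\text{for all }f\in V .
\end{equation}

Let $H_p$ be the matrix $(\mu_p(x^{i+i'}))_{0\leq i,i'<n}$, and let $l_p$ be its rank. As in item 3) of the Notation, $\mu_p$ is a linear form on the ring of functions of a divisor $D_p\leq\operatorname{div}\chi_0$ of degree $l_p$.

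By \eqref{separate} and the independence of $\alpha$ and $\beta$, the translates $\zeta^pD_p$ embed in $E$ and are pairwise disjoint there. So \eqref{relation} says that their sum is dependent for $V$. On an elliptic curve, a divisor of degree less than $d$ is never dependent for a line bundle of degree $d$. Hence
\begin{equation}\label{atleast}
\sum_pl_p\geq4n .
\end{equation}

\medskip

{\bf Step 2: rank estimates.} The vectors with $Q=1$ are $\pm(1,0)$, $\pm(0,1)$, $\pm(1,-1)$. These three pairs lie in the three non zero classes modulo $2\ZZ^2$. Fix one of these vectors $\delta$, and fix $e\in\ZZ^2$.

Consider the infinite block matrix, indexed by $m,m'\in\ZZ^2$, whose $(m,m')$ block is
$$\big(\la_\e(w^{m+m'+e}x^{i+i'})\big)_{0\leq i,i'<n}.$$
It is a Gram matrix for a bilinear form on $\hol(Z_\e)$, so it has rank at most $n$.

Let $\langle\ ,\ \rangle$ be the symmetric bilinear form with $\langle v,v\rangle=Q(v)$. Multiply the block row $m$ by $\e^{2Q(m+e/2)-\langle m,\delta\rangle}$, and the block column $m'$ by $\e^{2Q(m'+e/2)+\langle m',\delta\rangle}$. By the parallelogram law, the $(m,m')$ block becomes
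$$\e^{h(m-m')}\big(\mu_{\e,m+m'+e}(x^{i+i'})\big)_{i,i'},\qquad h(v):=Q(v)-\langle v,\delta\rangle=\frac{Q(2v-\delta)-1}{4}.$$
We have $h(v)\geq0$, with equality exactly for $v=0$ and $v=\delta$.

Letting $\e\to0$, we obtain a matrix of rank at most $n$ whose only possibly non zero blocks are
$$H_{2m+e}\ \text{ in position }(m,m),\qquad H_{2m+\delta+e}\ \text{ in position }(m+\delta,m).$$
It is a direct sum of block bidiagonal matrices, one for each line $\ell=p+\ZZ\delta$ contained in $e+2\ZZ^2+\ZZ\delta$.

Such a line splits into two classes modulo $2\delta$. Let $S_\ell$ and $S'_\ell$ be the sums of the $l_p$ over these two classes. A block bidiagonal matrix is block triangular with respect to either of its two diagonals. So the summand attached to $\ell$ has rank at least $\max(S_\ell,S_\ell')$.

Now let $e$ run through the two cosets of $2\ZZ^2+\ZZ\delta$. Summing over all the lines $\ell$ in the direction $\delta$, we get
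\begin{equation}\label{atmost}
\sum_pl_p=\sum_\ell(S_\ell+S'_\ell)\leq2\sum_\ell\max(S_\ell,S'_\ell)\leq4n .
\end{equation}

\medskip

{\bf Step 3: divisibility.} By \eqref{atleast}, equality holds throughout \eqref{atmost}. So $S_\ell=S'_\ell$ for every line $\ell$ in the direction $\delta$. This means that
$$P:=\sum_pl_pX^p\in\ZZ[X_1^{\pm1},X_2^{\pm1}]$$
is divisible by $1+X^\delta$.

This holds for all three directions. The elements $1+X_1$, $1+X_2$ and $1+X_1X_2^{-1}$ are pairwise non associate primes, so their product divides $P$. Evaluating at $X_1=X_2=1$, we find that $8$ divides $P(1,1)=4n$.
\end{proof}

\section{The order of the embedding of a general threefold of type $(1,1,d)$}

One case is left, and it follows from Iyer's theorem \cite[Theorem 1.3]{iyer}: {\em for $g\geq3$ and $d\leq2g+2$, a line bundle of type $(1,\dots,1,d)$ on an Abelian variety of dimension $g$ is never very ample.}

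\begin{lemma}\label{eight}
If $d=8m$, every polarized Abelian threefold of type $(1,1,d)$ satisfies $\nu(A,L)\leq2m$.
\end{lemma}

\begin{proof}
Replacing the basis vector $f_3$ of $\Lambda$ by $f_3/m$ gives an isogeny $\pi:A\to A'$ of degree $m$. We have $L\cong\pi^*L'$, with $L'$ of type $(1,1,8)$. By Iyer's theorem, $A'$ contains a dependent subscheme $Z$ of length $2$. Since $L'$ is a direct summand of $\pi_*L$, the subscheme $\pi^{-1}(Z)$, of length $2m$, is dependent for $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threefolds}]
Put $n=k+1$.

If $d>4n$, the general $L$ is $k$-very ample by Theorem \ref{asymptotic}.

If $d<4n$, no $L$ is $k$-very ample, by Proposition \ref{existence}.

If $d=4n$ and $n$ is even, no $L$ is $k$-very ample, by Lemma \ref{eight}.

If $d=4n$ and $n$ is odd, Proposition \ref{parity} shows that $L_\e$ is $k$-very ample for all small $\e$. This condition is Zariski open, so it holds for the general $(A,L)$.
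\end{proof}

\begin{thebibliography}{BBMT}

\bibitem[BaSz]{ba-sz} Th. Bauer, T. Szemberg, {\em Primitive higher order embeddings of abelian surfaces}, Trans. Amer. Math. Soc. 349 (1997), 1675--1683.

\bibitem[BBMT]{bbmt} A. Bayer, A. Bertram, E. Macr\`i, Y. Toda, {\em Bridgeland stability conditions on threefolds II: an application to Fujita's conjecture}, J. Algebraic Geom. 23 (2014), 693--710.

\bibitem[BMS]{bms} A. Bayer, E. Macr\`i, P. Stellari, {\em The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds}, Invent. Math. 206 (2016), 869--933.

\bibitem[BeSo]{be-so} M. Beltrametti, A. J. Sommese, {\em Zero cycles and $k$-th order embeddings of smooth projective surfaces}, Sympos. Math. XXXII, Academic Press (1991), 33--48.

\bibitem[BeRa]{be-ra} A. Bernardi, K. Ranestad, {\em On the cactus rank of cubic forms}, J. Symbolic Comput. 50 (2013), 291--297.

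\bibitem[BL]{b-l} C. Birkenhake, H. Lange, {\em Complex Abelian varieties}, second edition, Grundlehren 302, Springer (2004).

\bibitem[BuBu]{bu-bu} W. Buczy\'nska, J. Buczy\'nski, {\em Secant varieties to high degree Veronese reembeddings, catalecticant matrices and smoothable Gorenstein schemes}, J. Algebraic Geom. 23 (2014), 63--90.

\bibitem[Ca]{caucci} F. Caucci, {\em Higher order embeddings via the basepoint-freeness threshold}, arXiv:2404.03942.

\bibitem[DHS]{dhs} O. Debarre, K. Hulek, J. Spandaw, {\em Very ample linear systems on abelian varieties}, Math. Ann. 300 (1994), 181--202.

\bibitem[It]{ito} A. Ito, {\em Higher syzygies on general polarized abelian varieties of type $(1,\dots,1,d)$}, arXiv:2011.09687.

\bibitem[Iy]{iyer} J. N. Iyer, {\em Linear systems on abelian varieties of dimension $2g+1$}, Proc. Amer. Math. Soc. 130 (2002), 959--962; arXiv:math/0004110.

\bibitem[JP]{ji-pa} Z. Jiang, G. Pareschi, {\em Cohomological rank functions on abelian varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020), 815--846.

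\bibitem[Mu]{mukai} S. Mukai, {\em Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981), 153--175.

\bibitem[Te]{terakawa} H. Terakawa, {\em The $k$-very ampleness and $k$-spannedness on polarized abelian surfaces}, Math. Nachr. 195 (1998), 237--250.

\bibitem[Za]{zahariuc} A. Zahariuc, {\em Interpolation of fat points on K3 and abelian surfaces}, arXiv:2312.12092.

\end{thebibliography}

\end{document}
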